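# The maximum of the sequential empirical spectral process of sample covariance matrices

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mathbf x_1,\dots,\mathbf x_n$ be independent $p$-dimensional vectors with independent standardized real ($\beta=1$) or complex ($\beta=2$) entries having twelve moments. Let $\mathbf T_n$ be a positive definite matrix with spectrum bounded away from $0$ and $\infty$, and consider
$$\mathbf B_{n,t}=\frac1n\sum_{i=1}^{\lfloor nt\rfloor}\mathbf T_n^{1/2}\mathbf x_i\mathbf x_i^\star\mathbf T_n^{1/2}.$$
We prove that, as $p$ and $n$ grow proportionally, the maximum over time and over the bulk of the centered eigenvalue counting function of $\mathbf B_{n,t}$ equals
$$\frac1{\pi\sqrt\beta}\Big(2\log n-\frac34\log\log n\Big)+O_{\mathbb P}(1).$$
The same expansion, without the factor $1/\pi$, holds for the logarithm of the characteristic polynomial. At a single time we obtain the expansion predicted by Fyodorov, Hiary and Keating, again up to a tight error. Neither term depends on $\mathbf T_n$ or on the law of the entries. As an application we find the critical threshold of a sequential Kolmogorov–Smirnov test for sphericity.

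Keywords: sequential sample covariance matrix, empirical spectral process, log-correlated field, eigenvalue rigidity, sphericity test.

AMS subject classification: Primary 60B20, 60G70; Secondary 62H15.

## 1 Introduction

Many procedures for high-dimensional covariance matrices compare the sample eigenvalues with the law of Marčenko and Pastur (1967). Their calibration usually rests on the central limit theorem of Bai and Silverstein (2004) for linear spectral statistics. Motivated by change-point analysis, Dörnemann and Dette (2021) studied the sequential sample covariance matrix
$$\mathbf B_{n,t}=\frac1n\sum_{i=1}^{\lfloor nt\rfloor}\mathbf T_n^{1/2}\mathbf x_i\mathbf x_i^\star\mathbf T_n^{1/2}$$
and the sequential empirical spectral process
$$G_{n,t}(x)=p\big(F^{\mathbf B_{n,t}}(x)-\tilde F_{n,t}(x)\big).\tag{1.1}$$
Here $F^{\mathbf B_{n,t}}$ is the empirical spectral distribution and $\tilde F_{n,t}$ its deterministic approximation. They showed that $t\mapsto\int f\,dG_{n,t}$ converges to a Gaussian process if $f$ is analytic and the entries have twelve moments and a Gaussian fourth moment. See Bao et al. (2026) for recent work on spectral monitoring.

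In classical statistics the basic functional of a sequential empirical process is its supremum. Theorems for analytic $f$ do not determine the supremum of (1.1), because every scale down to the spacing of the eigenvalues contributes to it. For $\mathbf T_n=\mathbf I$ the macroscopic limit of (1.1) is a Gaussian free field (Dumitriu and Paquette, 2018; see Borodin, 2014, for Wigner matrices). One therefore expects the behaviour found for the discrete free field by Bramson and Zeitouni (2012).

For a single matrix, such predictions are due to Fyodorov et al. (2012) and Fyodorov and Simm (2016).

- For circular ensembles, the first two terms, tightness and convergence of the maximum were established by Arguin et al. (2017), Paquette and Zeitouni (2018, 2022) and Chhaibi et al. (2018).
- For unitarily invariant Hermitian ensembles, the leading term was found by Lambert and Paquette (2019) and Claeys et al. (2021). Lu and Yue (2026) treat the Laguerre unitary ensemble.
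- Augeri and Zeitouni (2025) obtained the second term for the characteristic polynomial of random Jacobi matrices.
- The closest result for general entries is that of Bourgade et al. (2025). They found the leading term in the bulk for Wigner matrices, and compared Gaussian-divisible matrices with the GOE up to a tight error.

Leading terms are also known for some other two-dimensional fields (Bourgade and Falconet, 2022; Cipolloni and Landon, 2025). For a general $\mathbf T_n$, the local law of Knowles and Yin (2017) bounds (1.1) by $n^\varepsilon$.

In this paper we determine the supremum of (1.1) in the bulk up to an error of order one, jointly in $t$ and $x$. The population covariance matrix is general, the entries may be discrete, and their fourth moments are arbitrary. The logarithm of the characteristic polynomial is treated at the same time. To our knowledge, the two-parameter result is new even for Gaussian data with $\mathbf T_n=\mathbf I$.

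The sequential point of view also supplies the proof. Along suitable complex lines, adding one observation changes the log-determinant by an approximate martingale increment with a universal variance. This lets us work directly with the given entries, without explicit formulas, Dyson Brownian motion or moment matching.

## 2 The maximum of the sequential spectral process

Write $\mathbf x_j=(x_{1j},\dots,x_{pj})^\top$. For $t>0$ and $z\in\mathbb C^+$, let $\underline s=\underline s_t(z)$ be the unique solution in $\mathbb C^+$ of
$$z=-\frac1{\underline s}+\frac1n\operatorname{tr}\mathbf T_n(\mathbf I+t\underline s\mathbf T_n)^{-1}.\tag{2.1}$$
It is the Stieltjes transform of a probability measure on $[0,\infty)$. The generalized Marčenko–Pastur law $\tilde F_{n,t}$ has Stieltjes transform $-(pz)^{-1}\operatorname{tr}(\mathbf I+t\underline s\mathbf T_n)^{-1}$. By Silverstein and Choi (1995), $\underline s_t$ extends continuously to $x>0$, where $\tilde F_{n,t}$ has the density
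$$f_{n,t}(x)=\frac{nt}{\pi p}\operatorname{Im}\underline s_t(x).$$
Besides (1.1) we consider
$$D_{n,t}(x)=\log|\det(\mathbf B_{n,t}-x)|-p\int\log|\lambda-x|\,d\tilde F_{n,t}(\lambda).$$

Let $\mathcal K=J\times I$, where $J=[t_0,t_1]\subset(0,1]$ and $I\subset(0,\infty)$ are compact intervals. One of them may be a single point. Let $d\in\{1,2\}$ be the dimension of $\mathcal K$, and put
$$\gamma=\sqrt{2d},\qquad b_n=\gamma\log n-\frac3{2\gamma}\log\log n .$$

**Theorem 2.1.** *Let $p/n\to y\in(0,\infty)$, and suppose that the following conditions hold for some $c>0$.*

*(a) For each $n$ the $x_{ij}$ are independent, with $\mathbb Ex_{ij}=0$, $\mathbb E|x_{ij}|^2=1$ and $\mathbb E|x_{ij}|^{12}\le1/c$. Either the $x_{ij}$ and $\mathbf T_n$ are real ($\beta=1$), or $\mathbb Ex_{ij}^2=0$ ($\beta=2$).*

*(b) $\mathbf T_n$ is deterministic and Hermitian, with spectrum in $[c,1/c]$.*

*(c) $f_{n,t}(x)\ge c$ for all $(t,x)\in\mathcal K$.*

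*Let $Z_n(t,x)$ be $\pi G_{n,t}(x)$, or $-\pi G_{n,t}(x)$, or, if $I$ is not a point, $D_{n,t}(x)$.*

*(1) There is a constant $C$ such that for all $A\ge1$*
$$\limsup_{n\to\infty}\mathbb P\Big(\sqrt\beta\sup_{\mathcal K}Z_n>b_n+A\Big)\le CAe^{-\gamma A}.$$

*(2) We have*
$$\lim_{A\to\infty}\limsup_{n\to\infty}\mathbb P\Big(\sqrt\beta\sup_{\mathcal K}Z_n<b_n-A\Big)=0 .$$

In particular, if neither $J$ nor $I$ is a point, then
$$\sup_{t\in J,\,x\in I}|G_{n,t}(x)|=\frac{2\log n-\frac34\log\log n}{\pi\sqrt\beta}+O_{\mathbb P}(1),\tag{2.2}$$
and for each fixed $t\in J$
$$\sup_{x\in I}D_{n,t}(x)=\sqrt{\frac2\beta}\Big(\log n-\frac34\log\log n\Big)+O_{\mathbb P}(1).\tag{2.3}$$

**Remark 2.1.**

(1) The twelve moments are those assumed by Dörnemann and Dette (2021), but their condition on the fourth moment is dropped. They center at $\lfloor nt\rfloor/n$ instead of $t$, which by Lemma 4.1 changes $Z_n$ by $O(1)$.

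(2) Problem 1 of Bourgade et al. (2025) asks, for Wigner matrices, for the expansion (2.3) with a remainder whose right tail is of order $ae^{-2a}$. For sample covariance matrices, Theorem 2.1 gives tightness of the remainder and an upper bound of this order.

(3) We do not prove that the $O_{\mathbb P}(1)$ terms converge in distribution. Condition (c) excludes the edges and cusps of the spectrum, and condition (b) excludes singular $\mathbf T_n$.

The theorem also identifies the largest displacement that a bulk eigenvalue undergoes during the observation period. Order the eigenvalues increasingly, and define the quantiles $x_{i,t}$ by $\tilde F_{n,t}(x_{i,t})=i/p$.

**Corollary 2.1.** *Under the assumptions of Theorem 2.1, if $I$ is not a point, then*
$$\sup_{t\in J}\ \max_{i:\,x_{i,t}\in I}\ p\,f_{n,t}(x_{i,t})\,\big|\lambda_i(\mathbf B_{n,t})-x_{i,t}\big|=\frac{b_n}{\pi\sqrt\beta}+O_{\mathbb P}(1).$$

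## 3 Monitoring sphericity with a Kolmogorov–Smirnov statistic

Suppose that we observe $\mathbf y_i=\boldsymbol\Sigma_i^{1/2}\mathbf x_i$ and wish to test
$$H_0:\ \boldsymbol\Sigma_1=\dots=\boldsymbol\Sigma_n=\sigma^2\mathbf T_n\quad\text{for some }\sigma^2>0,$$
where $\mathbf T_n$ is given. Sphericity is the case $\mathbf T_n=\mathbf I$. Put
$$\hat{\boldsymbol\Sigma}_{n,t}=\frac1n\sum_{i\le nt}\mathbf y_i\mathbf y_i^\star,\qquad\hat\sigma^2=\frac{\operatorname{tr}\hat{\boldsymbol\Sigma}_{n,1}}{\operatorname{tr}\mathbf T_n},\qquad\mathrm{KS}_n=\sup_{(t,x)\in\mathcal K}p\,\big|F^{\hat{\boldsymbol\Sigma}_{n,t}/\hat\sigma^2}(x)-\tilde F_{n,t}(x)\big| .$$

**Theorem 3.1.** *Let the assumptions of Theorem 2.1 hold with $d=2$.*

*(1) Under $H_0$, the statistic $\mathrm{KS}_n$ has the expansion (2.2).*

*(2) Let $t^\star\in[t_0,1)$. Suppose that $\boldsymbol\Sigma_i=\sigma^2\mathbf T_n$ for $i\le nt^\star$ and $\boldsymbol\Sigma_i=\sigma^2\mathbf T_n'$ for $i>nt^\star$, where $\|\mathbf T_n'\|$ is bounded and $|\operatorname{tr}(\mathbf T_n'-\mathbf T_n)|/\log n\to\infty$. Then $\mathrm{KS}_n/\log n\to\infty$ in probability.*

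**Remark 3.1.** Let $a_n\to\infty$ with $a_n=O(\log n)$. The test that rejects when $\mathrm{KS}_n>b_n/(\pi\sqrt\beta)+a_n$ has size tending to zero, whatever the fourth moments are. It detects a change of scale by a factor $1+\delta_n$ as soon as $|\delta_n|\gg(\log n)/n$. The threshold is sharp: with $-a_n$ in place of $a_n$, the size tends to one.

## 4 Proof of Theorem 2.1

### 4.1 Outline of the proof

To each point $(t,x)$ we attach a line in $\mathbb C^2$, and we follow the log-determinant along it as the observations arrive. When $\ell$ observations remain, the normalized increment has variance close to $1/\ell$. On the time scale $\log\ell$ we therefore see a family of approximate Brownian motions.

These lines are the characteristics of the equation derived by Marčenko and Pastur (1967). For characteristics in continuous matrix flows, see Huang and Landon (2019), von Soosten and Warzel (2019) and Bourgade (2022). Barriers and truncated moments go back to Bramson (1978), and Chhaibi et al. (2018) applied them to a recursion for circular ensembles.

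Three further ingredients give an error of order one:

- a local law that stays valid under exponential tilting, down to a bounded number of eigenvalues (Lemmas 4.3 and 4.6);
- the mean value property, which replaces chaining in the upper bound;
- a Bessel-type inequality, which replaces two-point estimates in the lower bound (Lemma 4.8).

The lemmas are stated in Section 4.2 and proved in the Appendix.

Throughout, $n$ is large and $N=\log n$. Constants $c,C$ depend only on $y$, $\mathcal K$ and the constant in Theorem 2.1, unless indicated otherwise. We extend the sample by independent standard Gaussian vectors. We write $\mathbb E_k$ for expectation given $\mathbf x_1,\dots,\mathbf x_k$, and $\|\cdot\|_s$ for the corresponding conditional $L^s$ norm.

Put $\mathbf T=\mathbf T_n$, $\boldsymbol\Theta=\mathbf T^{-1}$, $\mathbf r_j=\mathbf x_j/\sqrt n$, $\mathbf S_k=\sum_{j\le k}\mathbf r_j\mathbf r_j^\star$ and $\mathbf B_k=\mathbf T^{1/2}\mathbf S_k\mathbf T^{1/2}$. For $w=(z,\zeta)\in\mathbb C^2$ let $\mathbf W(w)=z\boldsymbol\Theta+\zeta\mathbf I$, and let $\eta(w)$ be the smallest eigenvalue of $\operatorname{Im}\mathbf W(w)$. On the convex set $\{\eta>0\}$ define
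$$\mathbf Q_k=(\mathbf S_k-\mathbf W)^{-1},\qquad\Lambda_k=\operatorname{tr}\log(z+\zeta\mathbf T-\mathbf B_k),\qquad m_k=\frac1n\big(\operatorname{tr}\boldsymbol\Theta\mathbf Q_k,\ \operatorname{tr}\mathbf Q_k\big),$$
$$q_k=1+\mathbf r_{k+1}^\star\mathbf Q_k\mathbf r_{k+1},\qquad M_k=\mathbb E_kq_k=1+\frac1n\operatorname{tr}\mathbf Q_k .$$
Logarithms have imaginary part in $[0,\pi]$. These functions are holomorphic, and they extend continuously to points with $\eta=0$ at which $\mathbf Q_k$ exists. By the determinant formula for rank-one perturbations and by differentiation,
$$\Lambda_{k+1}=\Lambda_k+\log q_k,\qquad\nabla\Lambda_k=-nm_k,\qquad\partial_\zeta m_k=\nabla M_k .\tag{4.1}$$

Let $\tilde\Lambda(t,z)=p\int\log(z-\lambda)\,d\tilde F_{n,t}(\lambda)$. Away from the eigenvalues,
$$Z_n(t,x)=\operatorname{Re}\omega\big(\Lambda_{\lfloor nt\rfloor}(x,0)-\tilde\Lambda(t,x)\big)\tag{4.2}$$
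for some $\omega\in\{1,i,-i\}$, which is fixed from now on. At an eigenvalue, $G_{n,t}$ equals its right limit and $D_{n,t}=-\infty$.

For a starting point $v=(z,\zeta)$, put $g=M_0(v)$ and
$$w_k=\Big(z,\ \zeta+\frac k{ng}\Big),\qquad\tau=\frac{|g|^2\operatorname{Im}\zeta}{\operatorname{Im}g},\qquad\ell_k=n\tau-k,\qquad u_k=\log\ell_k .$$
The second coordinate of $w_k$ has imaginary part $\ell_k\operatorname{Im}g/(n|g|^2)$. The process that we follow is
$$X_k=X_k(v)=\sqrt\beta\operatorname{Re}\omega\Big(\Lambda_k(w_k)-\Lambda_0(v)-k\big(\log g-1+1/g\big)\Big).$$
It is the real part of a holomorphic function of $v$, and $X_0=0$. The starting point attached to $(t,x)$ is $v(t,x)=(x,\,tx\underline s_t(x))$. We write $\mathcal V=v(\mathcal K)$.

### 4.2 Auxiliary results

**Lemma 4.1.** *On a fixed neighbourhood of $\mathcal K$ in $\mathbb R\times\overline{\mathbb C^+}$, the functions $\underline s_t(z)$ and $\tilde\Lambda(t,z)/n$ are Lipschitz, uniformly in $n$. For real $(t,x)$ in this neighbourhood and $v=v(t,x)$, we have $\zeta=-t/g$, $\tau=t$ and*
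$$\tilde\Lambda(t,x)=\Lambda_0(v)+nt\big(\log g-1+1/g\big).\tag{4.3}$$
*There is $c_0>0$ such that, on the $2c_0$-neighbourhood $\mathcal U^+$ of $\mathcal V$, the quantities $\eta(v)$, $\operatorname{Im}g$, $|g|$ and $\tau$ are of order one, $g$ and $\tau$ have bounded derivatives, and*
$$|1-s\,\partial_\zeta g/g^2|\ge c\qquad(0\le s\le\tau).\tag{4.4}$$

Let $\mathcal U$ be the closed $c_0$-neighbourhood of $\mathcal V$. The next lemma gives crude bounds that need no local law.

**Lemma 4.2.** *Let $\eta=\eta(w)>0$, $|m_k(w)|\le C$ and $|w'-w|\le C\eta$.*

*(i) If $\eta(w')\ge c\eta$, then $|m_k(w')|\le C'$.*

*(ii) If $\eta(w')\ge0$ and $\mathbf Q_k(w')$ exists, then $\operatorname{Re}\omega(\Lambda_k(w')-\Lambda_k(w))\le C'n\eta$ for each $\omega\in\{1,i,-i\}$.*

*(iii) Let $n\eta\ge c$. Let $\Xi$ be the supremum of $\sqrt\beta\operatorname{Re}\omega(\Lambda_{k'}(w')-\Lambda_k(w))$ over $k\le k'\le k+Cn\eta$ and over all $w'$ as above for which $\eta(w')\ge0$ and $\mathbf Q_{k'}(w')$ exists. Then $\mathbb E_ke^{2.1\,\Xi}\le e^{C'n\eta}$.*

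We measure the error in the local law along a characteristic by
$$\alpha_k=m_k(w_k)-m_0(v),\qquad\theta_k=\nabla M_k(w_k)-\bar\theta_k,\qquad\text{where }\ \bar\theta_k=\frac{\nabla g}{1-k\,\partial_\zeta g/(ng^2)} .$$
These errors are combined into
$$V_k=\big(\hat\ell_k\alpha_k,\ c_2\hat\ell_k^{\,2}\theta_k/n\big),\qquad R_k=\sqrt{1+|V_k|^2},\qquad\text{where }\ \hat\ell_k=\ell_ke^{C_0\ell_k/n}.$$
We call $k$ a *good step* for $v$ if
$$n|\operatorname{Im}z|\le c_1\ell_k\qquad\text{and}\qquad R_k\le c_1\ell_k .$$
The constant $C_0$ and then the small constants $c_2$ and $c_1$ are chosen in the proof of Lemma 4.3. At a good step, $\ell_k\ge1/c_1$ and $\eta(w_k)\asymp\eta(w_{k+1})\asymp\ell_k/n$. Let $\varrho$ be the first $k$ with $R_k>c_1\ell_k$.

**Lemma 4.3.** *Let $k$ be a good step for $v\in\mathcal U^+$. Then $R_{k+1}\le R_k+C$. Moreover, let $\mathcal J\ge0$ satisfy $\mathbb E_k\mathcal J\le1+CR_k/\ell_k$ and $\|\mathcal J-\mathbb E_k\mathcal J\|_2^2\le C/\ell_k$. Then, for every sufficiently large fixed $\lambda$,*
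$$\mathbb E_k\big[\mathcal Je^{\lambda R_{k+1}}\big]\le\Big(1-\frac1{2\ell_k}\Big)e^{\lambda R_k}+\frac{C_\lambda}{\ell_k}.$$

The fourth cumulants enter through the diagonal of the resolvent. Put $\eta_*=N^{-2}$.

**Lemma 4.4.** *With probability tending to one, for all $v\in\mathcal U$ and all good steps $k$,*
$$\frac1{n^2}\sum_i|\mathbf Q_k(w_{k+1})_{ii}|^2\le C\Big(\frac1n+\frac{\eta_*}{\ell_k}\Big).\tag{4.5}$$

If (4.5) fails for the first time at step $k$, we replace $\mathbf x_{k+1},\mathbf x_{k+2},\dots$ by independent standard Gaussian vectors. This changes the sample only with probability $o(1)$. The other lemmas use only that $\mathbf x_{k+1}$ satisfies (a) conditionally on the past. So we may assume from now on that *at each step, either (4.5) holds for all $v\in\mathcal U$ for which the step is good, or $\mathbf x_{k+1}$ is conditionally Gaussian.*

We say that a function $\Psi>0$ *controls* a real function $\Phi$ if
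$$|\partial_u^a\partial_X^b\Phi(u',X')|\le C\,\Psi(u,X)\,e^{2.1(X'-X)_+}\qquad(a+b\le3,\ |u'-u|\le1)$$
for all $X,X'$ and all $u,u'$ in the range considered. Write $\Phi_k=\Phi(u_k,X_k)$ and
$$\mathcal L=-\partial_u+\tfrac12\partial_X^2,\qquad\xi_k=\frac{q_k(w_{k+1})}{M_k(w_{k+1})}-1,\qquad e_k=\ell_k^{-3/2}+\frac1n+\frac{\eta_*}{\ell_k}+\frac{n|\operatorname{Im}z|}{\ell_k^2}.$$
The sum of the $e_k$ over all steps that can be good is bounded.

**Lemma 4.5.** *If $\Psi$ controls $\Phi$ and $k$ is a good step for $v\in\mathcal U$, then*
$$\big|\mathbb E_k\Phi_{k+1}-\Phi_k-\ell_k^{-1}(\mathcal L\Phi)_k\big|\le C\big(e_k+R_k^2/\ell_k^2\big)\Psi_k,$$
$$\Phi_{k+1}-\mathbb E_k\Phi_{k+1}=\phi_k\operatorname{Re}(\omega\xi_k)+\nu_k .$$
*Here $\phi_k$ is real and known at time $k$, $|\phi_k|\le C\Psi_k$, and $\|\nu_k\|_2\le C\Psi_k/\ell_k$.*

In the next lemma, $k_0\ge0$ is deterministic. We put $\Psi_k=\Psi(u_k,X_k-X_{k_0})$ for $k\ge k_0$, and $\Psi_k=\Psi(u_{k_0},0)$ for $k<k_0$.

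**Lemma 4.6.** *Let $v\in\mathcal U$, let $\Psi$ control itself, and let $\sigma$ be a stopping time such that all steps $k<\sigma$ are good. Suppose that $(\mathcal L\Psi)_k\le a_k\Psi_k$ for $k_0\le k<\sigma$, where the $a_k\ge0$ are deterministic and $\sum a_k/\ell_k\le C$. Then, for every fixed $\lambda$,*
$$\mathbb E\Psi_\sigma\le C'\Psi_0,\qquad\sup_k\mathbb E\big[\Psi_ke^{\lambda R_k};\,k\le\sigma\big]\le C_\lambda\Psi_0 .$$

Ballot estimates follow by applying Lemma 4.6 to an explicit supersolution of the heat equation. Let $\kappa=1/20$. Let $\langle y\rangle\ge1/2$ be smooth and equal to $|y|$ for $|y|\ge1$. For $r\ge1$ and $y\in\mathbb R$ put
$$U(r,y)=\frac{\langle y\rangle}{r^{3/2}}\exp\Big(\kappa^2r-\kappa\sqrt{\kappa^2r^2+y^2}\Big),\qquad\Gamma(r,y)=\frac y{r^{3/2}}\,e^{-y^2/2r}.$$
Then $\partial_r\Gamma=\frac12\partial_y^2\Gamma$, and
$$\tfrac12r^{-3/2}e^{-\kappa|y|}\le U(r,y)\le\langle y\rangle r^{-3/2}.\tag{4.6}$$

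**Lemma 4.7.** *(i) If $|r-r'|\le1$, all derivatives of $U$ and $\Gamma$ of order $0,\dots,3$ at $(r',y')$ are bounded by $CU(r,y)e^{|y-y'|/10}$.*

*(ii) If $y\ge1$ and $0\le b\le4/r$, then $-\partial_rU+\frac12\partial_y^2U-b\,\partial_yU\le Cr^{-4/3}U$.*

We use these functions through the identity
$$\mathcal L\Big[e^{\mu X+\mu^2u/2}\,U\big(u-u',\,f(u)-\mu u-X\big)\Big]=e^{\mu X+\mu^2u/2}\big(-\partial_rU+\tfrac12\partial_y^2U-f'\,\partial_yU\big),\tag{4.7}$$
in which $u'$ is a constant. It also holds with $\Gamma$ in place of $U$. Suppose that $1\le\mu\le2$ and that the derivatives of $f$ are bounded. Then, by Lemma 4.7(i), the function in brackets controls both itself and its analogue with $\Gamma$.

**Lemma 4.8.** *Let $w^{(i)}=(x_i,\zeta_i)$ be finitely many points with $x_i\in\mathbb R$, $\operatorname{Im}\zeta_i\asymp|\zeta_i|\asymp\eta$ and $|m_k(w^{(i)})|\le C$. Suppose that each interval of length $\eta$ contains $x_i$ for at most $D$ indices $i$. Then, for all complex $a_i$,*
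$$\Big\|\sum_ia_i\mathbf Q_k(w^{(i)})\Big\|_{\rm HS}^2\le C'D\,\frac n\eta\sum_i|a_i|^2 .$$

### 4.3 Proof of the upper bound

We may assume that $A$ is large. Define
$$H(u)=A+\gamma(N-u)+\frac3{2\gamma}\log\frac{1+u}{1+N},\qquad\psi(y)=e^{-\gamma y-\kappa|y|}.$$
Then $H(0)\le b_n+A$. The function $\psi$ is decreasing, and $\psi(y-s)\le e^{2.1s}\psi(y)$ for $s\ge0$.

Fix a small $\delta>0$. Call $(k,v)$ *admissible* if $v\in\mathcal U$, $\ell_k(v)\ge1$ and $\operatorname{dist}(v,\mathcal V)\le\delta\ell_k(v)/n$. Let $k_*$ be the first $k$ such that $X_k(v)>H(u_k(v))-1$ for some admissible $(k,v)$, with $k_*=\infty$ if there is none. For integers $j\ge0$ with $e^j\le n\max_{\mathcal U}\tau$, let $\mathcal V_j$ be the $\delta e^{j+2}/n$-neighbourhood of $\mathcal V$.

**Step 1: a one-point estimate.** Fix $j$ and $v\in\mathcal V_j$ with $u_0(v)\ge j-1$. Let $\sigma$ be the minimum of the following four times:

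- $k_*$;
- $\varrho$;
- the first $k$ with $u_k<j-1$;
- the first $k$ with $u_k>j+2$ and $X_k>H(u_k)-1$.

For small $\delta$, all steps before $\sigma$ are good and $u_\sigma\ge j-2$. Take
$$\Psi(u,X)=e^{\gamma(X-H(j))+d(u-j)}\,U\big(u-j+3,\ H(u)-X\big).$$
If $k<\sigma$ and $u_k>j+2$, then (4.7) and Lemma 4.7(ii) give $(\mathcal L\Psi)_k\le C(u_k-j+3)^{-4/3}\Psi_k$. At the remaining steps $(\mathcal L\Psi)_k\le C\Psi_k$, and the sum of $1/\ell_k$ over these steps is bounded. So Lemma 4.6 applies. Since $u_0=N+O(1)$ and $\gamma^2=2d$, (4.6) yields
$$\Psi_0\le CAe^{-\gamma A}e^{-d(N-j)}P_j,\qquad P_j=\Big(\frac{1+N}{(1+j)(1+|N-j|)}\Big)^{3/2}.$$
Note that $\sum_jP_j\le C$.

On $\{\sigma=\varrho\}$ we have $|m_\varrho(w_\varrho)|\le C$, by the first assertion of Lemma 4.3. Let $\Xi$ be the variable of Lemma 4.2(iii) at $(\varrho,w_\varrho)$, and put $X^*=X_\varrho+\Xi+C\ell_\varrho$. With large enough constants, $X^*$ dominates every later value $X_k$ for which $\ell_k>0$ and $\eta(w_k)>0$. If $v=v(t,x)$, it also dominates $\sqrt\beta Z_n(t',x')$ for all $(t',x')$ within $1/n$ of $(t,x)$. This follows from (4.2) and Lemma 4.1.

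By (4.6), $\psi(H(j)-X)\le Ce^{C|u-j|}\Psi(u,X)$ for $u\ge j-2$. Since $R_\varrho>c_1\ell_\varrho$, we can choose $\lambda$ so large that on $\{\sigma=\varrho\}$
$$\mathbb E_\varrho\,\psi(H(j)-X^*)\le e^{C\ell_\varrho}\Psi_\varrho\le e^{-\ell_\varrho}e^{\lambda R_\varrho}\Psi_\varrho .$$
Put $\Pi_j(v)=\Psi_\sigma+\psi(H(j)-X^*)\mathbf 1\{\sigma=\varrho\}$, and $\Pi_j(v)=0$ if $u_0(v)<j-1$. Summing over the possible values of $\varrho$ and using both parts of Lemma 4.6, we obtain
$$\mathbb E\,\Pi_j(v)\le CAe^{-\gamma A}e^{-d(N-j)}P_j .\tag{4.8}$$

**Step 2: the barrier is rarely crossed.** Suppose that $k_*<\infty$. Let $v_*$ be a point at which the crossing occurs, and let $j=\lfloor u_{k_*}(v_*)\rfloor$. Consider the ball $\mathcal B\subset\mathbb C^2$ of radius $\delta e^j/n$ around $v_*$. For small $\delta$ we have $\mathcal B\subset\mathcal V_j$, and $j-1\le u_{k_*}\le j+2$ on $\mathcal B$.

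The function $X_{k_*}$ is harmonic on $\mathcal B$, so its average over $\mathcal B$ is $X_{k_*}(v_*)\ge H(j)-C$. Since $(C+1-y)_+\le C'\psi(y)$, the average of $\psi(H(j)-X_{k_*})$ over $\mathcal B$ is at least $c$.

Let $v\in\mathcal B$. Every $k$ with $u_k(v)>j+2$ precedes $k_*$, and $(k,v)$ is admissible. Hence $\sigma=\min(k_*,\varrho)$, and in either case $\psi(H(j)-X_{k_*}(v))\le C\Pi_j(v)$. This proves
$$\mathbf 1\{k_*<\infty\}\le C\sum_j(n/e^j)^4\int_{\mathcal V_j}\Pi_j(v)\,dv .$$
The set $\mathcal V$ is a Lipschitz image of $\mathcal K$, so $\mathcal V_j$ has volume at most $C(e^j/n)^{4-d}$. By (4.8),
$$\mathbb P(k_*<\infty)\le CAe^{-\gamma A}\sum_jP_j\le C'Ae^{-\gamma A}.$$

**Step 3: passage to the real axis.** Take a $1/n$-net of $\mathcal K$ with at most $Cn^d$ points. Apply Step 1 with $j=0$ to the corresponding points of $\mathcal V$. If $k_*=\infty$, then $\sigma=\varrho$ for each of them. If in addition $\sqrt\beta\sup_{\mathcal K}Z_n>b_n+A$, then $X^*>H(0)$, and hence $\Pi_0\ge1$, for at least one of them. By (4.8), this has probability at most $CAe^{-\gamma A}$. Part (1) follows. $\square$

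### 4.4 Proof of the lower bound

Fix a large integer $L$ and a small $\varepsilon>0$. We shall let $n\to\infty$, then $\varepsilon\to0$, and then $L\to\infty$. The constants $C$ do not depend on $L$ or $\varepsilon$.

Consider the pairs $(k_1,x)$ in which $k_1=\lfloor nt\rfloor$ for some $t\in J$, and $x\in n^{-1}\mathbb Z$ lies in the middle half of $I$. If $I$ is a point, let $x$ be that point. The number of pairs is of order $n^d$, and we write $\operatorname{av}$ for the average over them.

To each pair attach $v=v((k_1+L)/n,x)$, so that $\ell_{k_1}=L$. Define $k_0$ by $\ell_{k_0}=\lfloor\varepsilon n\rfloor$, and put $\bar u=\log\lfloor\varepsilon n\rfloor$ and $\mu=b_n/N$. Then $1.4\le\mu\le2$ and
$$\frac{\mu^2}2=d-\frac{3\log N}{2N}+O\Big(\frac{\log^2N}{N^2}\Big).\tag{4.9}$$
For $k_0\le k\le k_1$ let
$$Y_k=L+\mu(\bar u-u_k)-(X_k-X_{k_0}),\qquad\mathcal E_k=e^{\mu(L-Y_k)+\mu^2(\bar u-u_k)/2},$$
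$$\Phi_k=\mathcal E_k\,\frac{\Gamma(u_k,Y_k)}{\Gamma(\bar u,L)},\qquad\Psi_k=\mathcal E_k\,\frac{U(u_k,Y_k)}{\Gamma(\bar u,L)} .$$
Before $k_0$ these processes are kept constant. Thus $\Phi_0=1$ and $\Psi_0\le2$. Also $\Gamma(\bar u,L)\asymp LN^{-3/2}$, and $\mathcal L\Phi=0$ by (4.7).

Put $h(u)=1+\log(1+\min(u,\bar u-u))$, and let $A_0$ be a constant to be chosen. Let $\sigma$ be the first $k\le k_1$ at which one of the following occurs:

- (S1) $R_k>\ell_k^{1/4}$;
- (S2) $k=k_0$ and $X_{k_0}<-A_0$;
- (S3) $k\ge k_0$ and $Y_k<h(u_k)$.

If none of them occurs, put $\sigma=k_1$ and say that the pair *survives*. All steps before $\sigma$ are good and satisfy $R_k^2/\ell_k^2\le e_k$.

For integers $j$ with $\lfloor\log L\rfloor\le j\le\bar u$, write $j_*=1+\min(j,\bar u-j)$. Apply Lemma 4.6 to $\mathcal E\,U(u-j+2,Y)$, stopping also when $u_k<j$. By (4.6), every stopping time $\sigma'\le\sigma$ satisfies
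$$\mathbb E\big[\mathcal E_{\sigma'}e^{-\kappa|Y_{\sigma'}|};\ \sigma'\ge k_0,\ \lfloor u_{\sigma'}\rfloor=j\big]\le CL(1+\bar u-j)^{-3/2}.\tag{4.10}$$

**Step 1: $\operatorname{av}\Phi_\sigma$ is close to one.** By Lemma 4.5, $\operatorname{av}\Phi_\sigma-1$ is the sum of a drift, a martingale formed from the $\nu_k$, and a martingale formed from the linear terms.

*The drift.* By Lemma 4.6, its $L^1$ norm is at most
$$C\sum_{k_0\le k<k_1}e_k\le C(L^{-1/2}+\varepsilon)+o(1).$$

*The terms $\nu_k$.* For $k_0\le k<\sigma$ we have
$$\mathbb E_k\Psi_{k+1}\le\big(1+Ce_k+Cu_k^{-4/3}/\ell_k\big)\Psi_k .$$
These factors are deterministic and have a bounded product. By the maximal inequality for supermartingales, $\operatorname{av}\Psi_{k\wedge\sigma}$ exceeds $\sqrt L$ for some $k$ with probability at most $CL^{-1/2}$.

By the Minkowski and Cauchy–Schwarz inequalities, the $k$-th increment of the martingale has conditional variance at most
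$$C\big(\operatorname{av}\Psi_{k\wedge\sigma}\big)\cdot\operatorname{av}\big(\Psi_k\ell_k^{-2}\mathbf 1\{k_0\le k<\sigma\}\big).$$
If we stop when the first average exceeds $\sqrt L$, the martingale therefore has variance at most $CL^{-1/2}$.

*The linear terms.* Let
$$\mathcal M_j=\sum_k\operatorname{av}\Big(\phi_k\operatorname{Re}(\omega\xi_k)\,\mathbf 1\{k_0\le k<\sigma,\ \lfloor u_k\rfloor=j\}\Big).$$
Its $k$-th increment is the real part of a centered quadratic form in $\mathbf x_{k+1}$. The points $w_{k+1}$ involved satisfy the assumptions of Lemma 4.8 with $\eta=e^j/n$ and $D=Ce^{dj}$. Each pair has at most $Ce^j$ steps with $\lfloor u_k\rfloor=j$. Hence
$$\mathbb E\mathcal M_j^2\le Ce^{d(j-N)}\max\mathbb E\big[\Psi_k^2;\,k<\sigma\big],$$
where the maximum runs over all pairs and all $k\ge k_0$ with $\lfloor u_k\rfloor=j$.

For such $k<\sigma$ we have $Y_k\ge h(u_k)$, and so $Y_k^2e^{-\mu Y_k}\le Cj_*^{-1}e^{-\kappa Y_k}$. Using (4.6) and the formula for $\mathcal E_k$, we get
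$$\Psi_k^2\le C_L(N/j)^3e^{\mu^2(\bar u-j)/2}\,j_*^{-1}\,\mathcal E_ke^{-\kappa Y_k}.$$
Now (4.9) and (4.10) give
$$\mathbb E\mathcal M_j^2\le C_L\varepsilon^d\,j_*^{-1}\,(N/j)^3\,N^{-\frac{3(\bar u-j)}{2N}}\,(1+\bar u-j)^{-3/2}\le C_L'\varepsilon^dj_*^{-5/2}.$$
The last inequality is immediate for $j\ge\bar u/2$. For $j<\bar u/2$ it follows from $N^{j/N}\le1+j$. Since $\sum_jj_*^{-5/4}\le C$, we conclude that $\mathbb E(\sum_j\mathcal M_j)^2\le C_L\varepsilon^d$.

Together, the three estimates show that $\mathbb P(\operatorname{av}\Phi_\sigma\ge1/2)\to1$ in the stated order of limits.

**Step 2: stopped pairs contribute little.** We bound the expectation of $(\Phi_\sigma)_+$ on each stopping event, uniformly over the pairs.

For (S1), Lemma 4.6 gives the bound $C\sum_{\ell\ge L}e^{-\ell^{1/4}}$.

For (S2), we have $\Phi_\sigma=1$. At the steps before $\sigma\wedge k_0$, the estimate (A.2) below gives $\|\xi_k\|_6\le C(\varepsilon n)^{-1/2}$. So all these $|\xi_k|$ are at most $1/2$, with probability $1-o(1)$. In that case (A.4) below gives
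$$|X_{\sigma\wedge k_0}|\le C\Big(1+\Big|\sum_{k<\sigma\wedge k_0}\xi_k\Big|+\sum_{k<\sigma\wedge k_0}|\xi_k|^2\Big).$$
The right side has expectation at most $C_\varepsilon$. Choose $A_0=A_0(\varepsilon,L)$ so that (S2) contributes at most $1/L+o(1)$.

For (S3), only $0<Y_\sigma<h(u_\sigma)$ matters. By (4.10), the part on which $\lfloor u_\sigma\rfloor=j$ contributes at most
$$C\Big(\frac N{j(1+\bar u-j)}\Big)^{3/2}(1+\log j_*)\,j_*^{\kappa}\le C'j_*^{-7/5}.$$
The sum over $j\le\bar u-\log L$ is $O((\log L)^{-2/5})$. For the remaining $j$ we have $(\Phi_\sigma)_+\le C\mathcal E_\sigma(\log L)/L$, and $\mathbb E\mathcal E_\sigma\le C$ by Lemma 4.6.

Finally, $\Gamma(\log L,y)/U(\log L,y)\to0$ as $y\to\infty$, while $\mathbb E\Psi_\sigma\le C$. Hence there is $A_1=A_1(L)$ such that survival with $Y_{k_1}>A_1$ contributes at most $1/L$.

Combine these bounds with Markov's inequality and Step 1. With probability tending to one in the stated order of limits, some pair survives with $Y_{k_1}\le A_1$. For this pair,
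$$X_{k_1}\ge\mu(\bar u-\log L)-A_0-A_1\ge b_n-C_{\varepsilon,L},\qquad|m_{k_1}(w_{k_1})|\le C .$$

**Step 3: passage to the real axis.** Take $t\in J$ with $\lfloor nt\rfloor=k_1$, and put $z=x+iL/n$. By Lemma 4.2(i), $|m_{k_1}(z,0)|\le C$. Apply Lemma 4.2(ii) with $w=(z,0)$ and $w'=w_{k_1}$, and then use Lemma 4.1. This gives
$$\sqrt\beta\operatorname{Re}\omega\big(\Lambda_{k_1}(z,0)-\tilde\Lambda(t,z)\big)\ge b_n-C'_{\varepsilon,L}.\tag{4.11}$$

If $\omega=\pm i$, apply Lemma 4.2(ii) with $-\omega$, $w=(z,0)$ and $w'=(x',0)$, and let $x'\downarrow x$. We obtain $\sqrt\beta Z_n(t,x)\ge b_n-C''_{\varepsilon,L}$.

If $\omega=1$, we use harmonic extension, as do Bourgade et al. (2025). The left side of (4.11) is the Poisson integral of $\sqrt\beta D_{n,t}$ at $z$. For $x'\notin I$ the Poisson kernel is at most $CLn^{-1}(1+x'^2)^{-1}$. Moreover,
$$D_{n,t}(x')\le p\log(1+|x'|)+\operatorname{tr}\mathbf B_n+p\int\big(\log|x'-\lambda|\big)_-\,d\tilde F_{n,t}(\lambda).$$
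So the complement of $I$ contributes at most $CL(1+n^{-1}\operatorname{tr}\mathbf B_n)$, which is bounded in probability. The integral over $I$ is at most $\sqrt\beta\,(\sup_ID_{n,t})_+$. Since $b_n\to\infty$, part (2) follows. $\square$

## 5 Proofs of Corollary 2.1 and Theorem 3.1

By Lemma 4.1, the densities $f_{n,t}$ are uniformly Lipschitz and bounded below near $\mathcal K$. Theorem 2.1 therefore also applies to slightly larger and slightly smaller intervals than $I$. We use the larger interval for upper bounds and the smaller one for lower bounds.

The inequality $\lambda_i(\mathbf B_{n,t})\le x$ is equivalent to
$$G_{n,t}(x)\ge p\big(\tilde F_{n,t}(x_{i,t})-\tilde F_{n,t}(x)\big).$$
For $|x-x_{i,t}|\le CN/n$, the right side equals $pf_{n,t}(x_{i,t})(x_{i,t}-x)+o(1)$. Corollary 2.1 now follows from Theorem 2.1 for $\pm G_{n,t}$.

In Theorem 3.1 we may take $\sigma^2=1$. In both parts $\operatorname{tr}\hat{\boldsymbol\Sigma}_{n,1}$ has bounded variance, so $\hat\sigma^2=\mathbb E\hat\sigma^2+O_{\mathbb P}(1/n)$. Under $H_0$ we have, uniformly on $\mathcal K$,
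$$p\big(F^{\hat{\boldsymbol\Sigma}_{n,t}/\hat\sigma^2}(x)-\tilde F_{n,t}(x)\big)=G_{n,t}(\hat\sigma^2x)+O_{\mathbb P}(1).$$
This proves (1).

In the situation of (2), for each fixed $a>0$ we have $|\hat\sigma^2-1|\ge aN/n$ with probability tending to one. Evaluate the statistic at $t_0$ and at the midpoint of $I$. Since $\hat{\boldsymbol\Sigma}_{n,t_0}=\mathbf B_{n,t_0}$ and distribution functions are monotone,
$$\mathrm{KS}_n\ge caN-\sup_I|G_{n,t_0}|$$
on this event. The supremum is $O_{\mathbb P}(N)$ and $a$ is arbitrary, which proves (2). $\square$

## Appendix A. Details for the arguments in Section 4.2

We first record two resolvent estimates. The identity
$$\operatorname{Im}\mathbf Q=\mathbf Q(\operatorname{Im}\mathbf W)\mathbf Q^\star=\mathbf Q^\star(\operatorname{Im}\mathbf W)\mathbf Q$$
shows that $\|\mathbf Q\|\le1/\eta$. It also shows that $\|\mathbf Q\mathbf r\|^2$ and $\|\mathbf Q^\star\mathbf r\|^2$ are at most $\operatorname{Im}(\mathbf r^\star\mathbf Q\mathbf r)/\eta$ for every vector $\mathbf r$. Hence, for multi-indices $a$ with $1\le|a|\le3$,
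$$\|\mathbf Q\|_{\rm HS}^2\le\frac{n\operatorname{Im}M}\eta,\qquad|\partial^aq|\le\frac{C\operatorname{Im}q}{\eta^{|a|}},\qquad|\partial^am|\le\frac{C\operatorname{Im}M}{\eta^{|a|}} .\tag{A.1}$$
Under (a), Lemma B.26 of Bai and Silverstein (2010) gives $\|\mathbf x^\star\mathbf A\mathbf x-\operatorname{tr}\mathbf A\|_6\le C\|\mathbf A\|_{\rm HS}$ for every deterministic matrix $\mathbf A$. So if $|M|\le C$, then
$$\|\partial^a(q-M)\|_6\le C'\eta^{-|a|}(n\eta)^{-1/2}\qquad(0\le|a|\le2).\tag{A.2}$$

### A.1 Proof of Lemma 4.1

We have $g(z,\zeta)=1-n^{-1}\sum_i(z\vartheta_i+\zeta)^{-1}$, where the $\vartheta_i$ are the eigenvalues of $\boldsymbol\Theta$. With $\zeta=tz\underline s$, equation (2.1) becomes
$$\zeta+t/g(z,\zeta)=0 .$$

Let $(t,x)\in\mathcal K$. Condition (c) gives $\operatorname{Im}\zeta\ge c$, so $|g|\le C$. If $|\zeta|$ were large, $g$ would be close to $1$, which contradicts $|\zeta|=t/|g|$. Hence $|\zeta|$, $|g|$ and $\operatorname{Im}g=|g|^2\operatorname{Im}\zeta/t$ are of order one, and $\tau=t$.

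Taking the imaginary part of $g$ and differentiating $g$, we find
$$\frac tn\sum_i|x\vartheta_ig-t|^{-2}=1,\qquad\frac{t\,\partial_\zeta g}{g^2}=\frac tn\sum_i(x\vartheta_ig-t)^{-2}.$$
The numbers $x\vartheta_ig-t$ are bounded and have imaginary part at least $c$. Therefore $\operatorname{Re}(t\,\partial_\zeta g/g^2)\le1-c$, which gives (4.4) on $\mathcal V$. Near $\mathcal V$ the derivatives of $g$ are bounded, so all these estimates extend to $\mathcal U^+$.

By (4.4) and the implicit function theorem, the equation has a solution $\zeta(t,z)$ with bounded derivatives on a fixed neighbourhood of $(t,x)$. There $\zeta/(tz)\in\mathbb C^+$, so it coincides with $\underline s_t(z)$ for $\operatorname{Im}z\ge0$.

Finally, consider $\Lambda_0(z,-t/g)+nt(\log g-1+1/g)$ as a function of $z$ and $g$. Its derivative in $g$ vanishes at $g=-1/(z\underline s_t(z))$. Along this solution, its derivative in $z$ is therefore $\operatorname{tr}(z+\zeta\mathbf T)^{-1}=\partial_z\tilde\Lambda$. Both functions equal $p\log z+o(1)$ as $z\to i\infty$, so they agree. This proves (4.3) and the Lipschitz bound for $\tilde\Lambda/n$. $\square$

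### A.2 Proof of Lemma 4.2

Let $\mathbf E=\mathbf W(w')-\mathbf W(w)$, $\mathbf Q=\mathbf Q_k(w)$ and $\mathbf Q'=\mathbf Q_k(w')$. Then $\|\mathbf E\|\le C\eta$ and $\mathbf Q'-\mathbf Q=\mathbf Q'\mathbf E\mathbf Q$.

(i) Here $\|\mathbf Q'\|_{\rm HS}\le C\|\mathbf Q\|_{\rm HS}$. So $|m_k(w')-m_k(w)|\le Cn^{-1}\eta\|\mathbf Q\|_{\rm HS}^2\le C'$.

(ii) Let $\epsilon_i$ be the eigenvalues of $\mathbf E\mathbf Q$. The resolvent exists on the whole segment from $w$ to $w'$, so $1-s\epsilon_i\ne0$ for $0\le s\le1$. Therefore
$$\Lambda_k(w')-\Lambda_k(w)=\sum_i\operatorname{Log}(1-\epsilon_i),$$
with the principal branch. For $\omega\in\{1,i,-i\}$ we have $\operatorname{Re}\omega(\operatorname{Log}(1-\epsilon)+\epsilon)\le C|\epsilon|^2$. It remains to note that
$$\Big|\sum_i\epsilon_i\Big|\le n|w'-w|\,|m_k(w)|\le Cn\eta,\qquad\sum_i|\epsilon_i|^2\le\|\mathbf E\mathbf Q\|_{\rm HS}^2\le Cn\eta .$$

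(iii) By (4.1) and (A.1), each step changes $m(w)$ by at most $C/(n\eta)$. So $|m_{k'}(w)|\le C$ throughout the range of $k'$. By (ii) and (4.1),
$$\Xi\le Cn\eta+\sqrt2\sum_{k\le k'\le k+Cn\eta}\big(\pi+\log_+|q_{k'}(w)|\big).$$
By (A.2), $\mathbb E_{k'}|q_{k'}(w)|^3\le C$. Since $2.1\sqrt2<3$, successive conditioning proves the claim. $\square$

### A.3 Proof of Lemma 4.3

Write $\ell=\ell_k$, and recall that $\ell\le Cn$. At a good step $|\alpha_k|\le c_1$. By (A.1), on the segment from $w_k$ to $w_{k+1}$ we therefore have $|M_k|\asymp1$ and
$$|M_k-g|\le|\alpha_k|+\frac C\ell,\qquad|\nabla M_k-\bar\theta_k|\le|\theta_k|+\frac{Cn}{\ell^2},\qquad|\partial^am_k|\le C\Big(\frac n\ell\Big)^{|a|}.\tag{A.3}$$
In particular $|\theta_k|\le Cn/\ell$. In the rest of the proof, $q=q_k$, $M=M_k$, $\chi=\log q-\log M$ and their derivatives are evaluated at $w_{k+1}$.

**Step 1: the noise.** We claim that for $|a|\in\{1,2\}$
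$$|\partial^a\chi|\le C(n/\ell)^{|a|},\qquad\|\partial^a\chi\|_2\le C(n/\ell)^{|a|}\ell^{-1/2},\qquad|\mathbb E_k\partial^a\chi|\le C(n/\ell)^{|a|}\ell^{-1}.$$
Consider first $P_a=\partial^aq/q-\partial^aM/M$. The first bound for $P_a$ follows from (A.1). The second follows from (A.2) and the identity
$$MP_a=\partial^a(q-M)-\frac{\partial^aq}q\,(q-M).$$
The same identity gives $M\,\mathbb E_kP_a=-\mathbb E_k[P_a(q-M)]$, which yields the third. The claim follows because, for $|a|=|b|=1$,
$$\partial^a\chi=P_a,\qquad\partial^{a+b}\chi=P_{a+b}-P_aP_b-\frac{P_a\,\partial^bM+P_b\,\partial^aM}M .$$

**Step 2: the drift.** By (4.4), $\bar\theta_k$ is bounded and
$$\bar\theta_{k+1}-\bar\theta_k=\frac{\bar\theta_k\bar\theta_{k,2}}{ng^2}+O(n^{-2}),$$
where $\bar\theta_{k,2}$ is the second coordinate of $\bar\theta_k$. Taylor's formula and (4.1) give
$$\alpha_{k+1}-\alpha_k=-\frac{\nabla\chi}n+\frac{\nabla M}n\Big(\frac1g-\frac1M\Big)+O(\ell^{-2}),$$
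$$\theta_{k+1}-\theta_k=-\frac{\nabla\partial_\zeta\chi}n+\frac{\nabla\partial_\zeta M}n\Big(\frac1g-\frac1M\Big)+\frac1n\Big(\frac{\nabla M\,\partial_\zeta M}{M^2}-\frac{\bar\theta_k\bar\theta_{k,2}}{g^2}\Big)+O(n\ell^{-3}).$$
Only the terms containing $\chi$ depend on $\mathbf x_{k+1}$.

By (A.3), the vectors $\nabla M/M$ and $\bar\theta_k/g$ differ by $O(|\theta_k|+|\alpha_k|+n/\ell^2)$. Both are $O(\min(n/\ell,\ 1+|\theta_k|+n/\ell^2))$. With Step 1 we obtain a constant $C_0$, independent of the weights in $V_k$, such that
$$|\mathbb E_k\alpha_{k+1}|\le\Big(1+C_0\frac{1+|\theta_k|}n\Big)|\alpha_k|+\frac{C_0}{\ell^2},$$
$$|\mathbb E_k\theta_{k+1}|\le\Big(1+C_0\frac{1+|\theta_k|}n\Big)|\theta_k|+\frac{C_0n}{\ell^2}|\alpha_k|+\frac{C_0n}{\ell^3}.$$
This is the constant used in $\hat\ell_k$, so that $\hat\ell_{k+1}/\hat\ell_k=(1-1/\ell)e^{-C_0/n}$.

Choose $c_2$ so small that, after weighting, the term with $|\alpha_k|$ in the second inequality contributes at most $|V_k|/(4\ell)$. Then choose $c_1\le c_2/(4C_0)$, so that $C_0|\theta_k|/n\le1/(4\ell)$ at good steps. It follows that
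$$|\mathbb E_kV_{k+1}|\le\Big(1-\frac1{2\ell}\Big)|V_k|+\frac C\ell .$$
By Step 1, $V_{k+1}-\mathbb E_kV_{k+1}$ is bounded by $C$ and has conditional second moment at most $C/\ell$. In particular $R_{k+1}\le R_k+C$.

**Step 3: the exponential moment.** Put $\bar R=(1+|\mathbb E_kV_{k+1}|^2)^{1/2}$, so that $\bar R\le(1-\frac1{2\ell})R_k+C/\ell$. The first two derivatives of $V\mapsto\exp(\lambda\sqrt{1+|V|^2})$ are bounded by $C_\lambda$ times the function itself. Hence $e^{\lambda(R_{k+1}-\bar R)}$ has conditional mean at most $1+C_\lambda/\ell$ and conditional variance at most $C_\lambda/\ell$. By the Cauchy–Schwarz inequality,
$$\mathbb E_k\big[\mathcal Je^{\lambda R_{k+1}}\big]\le e^{\lambda R_k}\exp\Big(\frac{C_\lambda+CR_k-\lambda R_k/2}\ell\Big).$$
Let $\lambda\ge4C$. If $\lambda R_k/4\ge C_\lambda+1$, the last factor is at most $1-1/(2\ell)$. Otherwise $R_k$ is bounded in terms of $\lambda$, and the assertion holds with a larger $C_\lambda$. $\square$

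### A.4 Proof of Lemma 4.4

**Step 1: large imaginary parts.** Take an $\eta_*^2$-net of the points of $\mathcal U^+$ with real first coordinate. It has $O(\eta_*^{-6})$ elements. We show that, with probability tending to one, $|\mathbf Q_k(w_k)_{ii}|\le C$ for all net points, all $i$, and all $k$ with $\ell_k\ge cn\eta_*$.

Fix a net point. Lemma 4.3 with $\mathcal J=1$ gives $\mathbb E[e^{\lambda R_k};k\le\varrho]\le C$. Together with (A.2), this shows that outside an event of probability $O(1/n)$,
$$R_k\le N^2\qquad\text{and}\qquad|q_k(w_{k+1})-g|\le n^{-1/10}$$
for all such $k$.

Put $\mathbf Q=\mathbf Q_k(w_{k+1})$ and $s_k=(\mathbf Q\mathbf r_{k+1}\mathbf r_{k+1}^\star\mathbf Q)_{ii}$. Then $\mathbb E_ks_k=(\mathbf Q^2)_{ii}/n$ and $\|s_k\|_6\le Cn^{-1}\eta_*^{-2}$. The Sherman–Morrison formula gives
$$\mathbf Q_{k+1}(w_{k+1})_{ii}-\mathbf Q_k(w_k)_{ii}=-\frac{s_k-\mathbb E_ks_k}g+s_k\Big(\frac1g-\frac1{q_k(w_{k+1})}\Big)+O(n^{-2}\eta_*^{-3}).$$
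By Burkholder's inequality, all partial sums of $s_k-\mathbb E_ks_k$ and of $|s_k|-\mathbb E_k|s_k|$ are bounded by one, outside an event of probability $O(n^{-3}\eta_*^{-12})$. The diagonal entry then changes in total by at most $C+Cn^{-1/10}\eta_*^{-2}$, and its initial value is bounded. A union bound over $i$ and over the net completes this step.

**Step 2: all good steps.** Let $k$ be good for $v\in\mathcal U$, and put $\eta'=\ell_k/n+\eta_*$. Replace $z$ by $\operatorname{Re}z$. Next, move $\zeta$ by $O(\eta_*)$ so that the second coordinate of $w_k$ increases by $i\eta_*$, which is possible by (4.4). Then round to the net.

If $c_1$ is small, this gives a net point $v'$ with $\ell_k(v')\asymp n\eta'$ and $|w_k(v')-w_{k+1}(v)|\le C\eta'$. Let $\mathbf Q=\mathbf Q_k(w_{k+1}(v))$ and $\mathbf Q'=\mathbf Q_k(w_k(v'))$. By Step 1, $|\mathbf Q'_{ii}|\le C$, and so $\|\mathbf Q'\mathbf e_i\|^2\le C/\eta'$. The resolvent identity gives
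$$|\mathbf Q_{ii}-\mathbf Q'_{ii}|^2\le C\eta'\|\mathbf Q^\star\mathbf e_i\|^2 .$$
Summing over $i$ and using $\|\mathbf Q\|_{\rm HS}^2\le Cn^2/\ell_k$ proves (4.5). $\square$

### A.5 Proof of Lemma 4.5

We keep the notation of Section A.3 and write $\xi=\xi_k$. By (4.1),
$$X_{k+1}-X_k=\sqrt\beta\operatorname{Re}(\omega\chi)+\rho,\qquad\rho=\sqrt\beta\operatorname{Re}\omega\Big(\log M-\log g-\int_0^1\Big(\frac{M_k(w_{k+s})}g-1\Big)ds\Big).\tag{A.4}$$
The term $\rho$ is known at time $k$, and (A.3) gives $|\rho|\le C(R_k^2/\ell^2+1/n)$. If $|\xi|\le1/2$, then $\chi=\operatorname{Log}(1+\xi)$.

For matrices $\mathbf A,\mathbf A'$, assumed symmetric if $\beta=1$, a direct computation gives
$$\mathbb E(\mathbf x^\star\mathbf A\mathbf x-\operatorname{tr}\mathbf A)(\mathbf x^\star\mathbf A'\mathbf x-\operatorname{tr}\mathbf A')=\frac2\beta\operatorname{tr}\mathbf A\mathbf A'+\sum_i\Big(\mathbb E|x_i|^4-1-\frac2\beta\Big)A_{ii}A'_{ii}.$$
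We apply this with $\mathbf A=\mathbf Q=\mathbf Q_k(w_{k+1})$ and $\mathbf A'\in\{\mathbf Q,\mathbf Q^\star\}$. The last sum either vanishes or is bounded by (4.5).

By (A.3), $n^{-2}\operatorname{tr}\mathbf Q^2=\partial_\zeta M/n=O(1/n+R_k/\ell^2)$. Further,
$$n\operatorname{Im}M=\operatorname{tr}\mathbf Q(\operatorname{Im}\mathbf W)\mathbf Q^\star=\Big(\frac{(\ell-1)\operatorname{Im}g}{n|g|^2}+O(|\operatorname{Im}z|)\Big)\operatorname{tr}\mathbf Q\mathbf Q^\star,$$
and $M=g+O(R_k/\ell)$. It follows that
$$\mathbb E_k|\xi|^2=\frac2{\beta\ell}+O\Big(e_k+\frac{R_k}{\ell^2}\Big),\qquad\mathbb E_k\xi^2=O\Big(e_k+\frac{R_k}{\ell^2}\Big).$$
Thus $\Delta=\sqrt\beta\operatorname{Re}(\omega\xi)$ is centered, with variance $1/\ell+O(e_k+R_k/\ell^2)$. This is where $\mathbf T$ and the law of the entries drop out.

With $\Phi$ and its derivatives evaluated at $(u_{k+1},X_k+\rho)$, we have
$$\Phi_{k+1}=\Phi+\partial_X\Phi\cdot\Big(\Delta-\frac{\sqrt\beta}2\operatorname{Re}(\omega\xi^2)\Big)+\frac12\partial_X^2\Phi\cdot\Delta^2+O(\Psi_k|\xi|^3).$$
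For $|\xi|\le1/2$ this is Taylor's formula. For $|\xi|>1/2$ every term is $O(\Psi_k|\xi|^3)$, because $\operatorname{Re}(\omega\chi)\le\pi+\log(1+|\xi|)$ and $2.1\sqrt\beta<3$.

Finally, $\|\xi\|_6\le C\ell^{-1/2}$ by (A.2), and $u_{k+1}-u_k=-1/\ell+O(\ell^{-2})$. Both assertions follow, with $\phi_k=\sqrt\beta\,\partial_X\Phi$. $\square$

### A.6 Proof of Lemma 4.6

We may assume that $\lambda$ is large. Put
$$S_k=\mathbb E\Psi_{k\wedge\sigma},\qquad S_k'=\mathbb E\big[\Psi_ke^{\lambda R_k};\,k\le\sigma\big].$$
Lemma 4.5 gives
$$S_{k+1}\le S_k+C(a_k/\ell_k+e_k)S_k' .$$
It also shows that $\mathcal J=\Psi_{k+1}/\Psi_k$ satisfies the assumptions of Lemma 4.3 on $\{k<\sigma\}$. Hence
$$S'_{k+1}\le\Big(1-\frac1{2\ell_k}\Big)S_k'+\frac{C_\lambda}{\ell_k}S_k .$$
Since $R_0=1$, induction in the second inequality gives $S_k'\le C_\lambda'\max_{i\le k}S_i$. The first inequality then yields
$$\max_kS_k\le\Psi_0\prod_k\big(1+C_\lambda''(a_k/\ell_k+e_k)\big),$$
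and the product is bounded. $\square$

### A.7 Proof of Lemma 4.7

Let $\varphi=\kappa^2r-\kappa\sqrt{\kappa^2r^2+y^2}$.

(i) For $r\ge1$, the derivatives of $\varphi$ of orders one to three are bounded, and $|\partial_y\varphi|\le\kappa$. Also $\langle y'\rangle\le C\langle y\rangle e^{\kappa|y-y'|}$. This proves the claim for $U$.

Put $s=|y|/r$. The derivatives of $\Gamma$ are bounded by $C\langle y\rangle r^{-3/2}(1+s)^6e^{-rs^2/2}$. Moreover,
$$\frac{rs^2}2+\varphi=r\Big(\frac{s^2}2+\kappa^2-\kappa\sqrt{\kappa^2+s^2}\Big)\ge\frac{s^2}2-\kappa s,$$
since the bracket is nonnegative and $r\ge1$. So the derivatives of $\Gamma$ are bounded by $CU$.

(ii) Put $a=\kappa r/\sqrt{\kappa^2r^2+y^2}\in(0,1]$. For $y\ge1$, differentiation gives
$$\frac{-\partial_rU+\frac12\partial_y^2U}U=\frac{3-2a-a^3}{2r}-\frac{\kappa^2(1-a)^2}2,\qquad-\frac{\partial_yU}U\le\kappa\sqrt{1-a^2}.$$
The expression in (ii), divided by $U$, is thus at most $C\sqrt{1-a}/r-\kappa^2(1-a)^2/2$. Its maximum over $a$ is $O(r^{-4/3})$. $\square$

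### A.8 Proof of Lemma 4.8

Let $z_i=x_i+\mathrm i\eta$ and $\mathbf R_i=(\mathbf B_k-z_i)^{-1}$, so that $\mathbf Q_k(z_i,0)=\mathbf T^{1/2}\mathbf R_i\mathbf T^{1/2}$. By Lemma 4.2(i), $|\operatorname{tr}\mathbf R_i|\le Cn$, and hence $\|\mathbf R_i\|_{\rm HS}^2\le Cn/\eta$. Applying the resolvent identity twice gives
$$\mathbf Q_k(w^{(i)})=\mathbf T^{1/2}\big(\mathbf R_i+\mathbf R_i\mathbf E_i\mathbf R_i\big)\mathbf T^{1/2},\qquad\|\mathbf E_i\|\le C\eta .$$
It therefore suffices to show that the Gram matrices of $(\mathbf R_i)$ and of $(\mathbf R_i\mathbf E_i\mathbf R_i)$ have norm at most $CDn/\eta$. We use the two facts
$$\mathbf R_i\mathbf R_j^\star=\frac{\mathbf R_i-\mathbf R_j^\star}{z_i-\bar z_j},\qquad\sum_j\frac\eta{|z_i-\bar z_j|^2}\le\frac{CD}\eta .\tag{A.5}$$

The first Gram matrix has entries $(\operatorname{tr}\mathbf R_i-\overline{\operatorname{tr}\mathbf R_j})/(z_i-\bar z_j)$. So we need only bound the norm of the matrix $(\mathrm i/(z_i-\bar z_j))_{i,j}$ by $CD/\eta$. Its quadratic form is nonnegative and equals
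$$\int_0^\infty\Big|\sum_ia_ie^{\mathrm isx_i}\Big|^2e^{-2\eta s}\,ds\ \le\ \int_{\mathbb R}\Big|\sum_ia_ie^{\mathrm isx_i}\Big|^2e^{-2\eta|s|}\,ds\ =\ \sum_{i,j}\frac{4\eta\,a_i\bar a_j}{|z_i-\bar z_j|^2}.$$
The required bound follows from (A.5) and Schur's test.

The entries of the second Gram matrix are bounded by
$$C\eta^2\|\mathbf R_i\mathbf R_j^\star\|_{\rm HS}^2\le\frac{C'n\eta}{|z_i-\bar z_j|^2}.$$
Schur's test and (A.5) complete the proof. $\square$
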